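\documentclass[leqno]{amsart}
\usepackage{amssymb}
\newcommand{\R}{{\mathbb R}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\hH}{{\hat H}}
\newcommand{\Ric}{{\mathsf{Ric}}}
\newcommand{\vol}{{\mathsf{vol}}}
\newcommand{\sym}{{\mathsf{sym}}}
\newcommand{\Lie}{{\mathcal L}}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{corollary}[thm]{Corollary}
\numberwithin{equation}{section}

\begin{document}

\title{Can a compact Cauchy horizon in vacuum be degenerate?}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The generators of a compact Cauchy horizon wind densely in tori, and the periods of a parallel $1$-form on these tori decide whether they are complete. If the Ricci curvature is nonnegative on timelike vectors, they never are. Thus compact vacuum Cauchy horizons are non-degenerate, as Moncrief and Isenberg conjectured, and all of them are Killing horizons. For analytic metrics the last conclusion holds with any cosmological constant.
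\end{abstract}

\maketitle

\section{Introduction}

An affine structure on an oriented circle has one invariant, the period of its connection form. It measures how the velocity of a geodesic is rescaled after one circuit, and it vanishes exactly when the structure is complete. The Cauchy horizon of Misner's flat two-dimensional spacetime is such a circle, and its period is not zero.

We ask whether every compact Cauchy horizon behaves in this way. A Cauchy horizon bounds the part of a spacetime which is determined by initial data. It is ruled by null geodesics, its {\em generators,\/} which need not close up. A compact horizon is {\em degenerate\/} if its generators are complete, and is a {\em Killing horizon\/} if they are orbits of a Killing field. Moncrief and Isenberg \cite{MI83,IM85} proposed that every compact Cauchy horizon in vacuum is a Killing horizon, so that this failure of determinism requires symmetric initial data. They also conjectured that such a horizon is never degenerate (see \cite{MI20}).

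We prove both statements, for smooth metrics in every dimension. {\em If the Ricci curvature is nonnegative on timelike vectors, every generator of a compact future Cauchy horizon is future incomplete\/} (Theorem~\ref{thm:main}). The known results on non-degenerate horizons therefore always apply, and {\em every compact Cauchy horizon in a Ricci-flat spacetime is a Killing horizon\/} (Corollary~\ref{cor:vacuum}).

With a positive cosmological constant, degenerate Cauchy horizons do exist. Nevertheless, {\em every compact Cauchy horizon in an analytic Einstein spacetime is a Killing horizon\/} (Theorem~\ref{thm:analytic}). The same argument gives the horizon Killing field of an analytic stationary extremal black hole, which Hollands and Ishibashi \cite{HI} constructed under a Diophantine condition on the angular velocities. No such condition is needed.

Moncrief and Isenberg \cite{MI83,IM85} found the Killing field for analytic four-dimensional metrics with closed generators. Later \cite{MI20} they treated non-degenerate horizons whose generators fill $2$-tori. The smooth theory was begun by Friedrich, R\'acz and Wald \cite{FRW}. Petersen and R\'acz \cite{PR} and Petersen \cite{Pe} obtained the Killing field when the surface gravity is a nonzero constant. Reiris and Bustamante \cite{RB} and Gurriaran and Minguzzi \cite{GM} reduced that hypothesis to non-degeneracy. In the degenerate case Hounnonkpe and Minguzzi \cite{HM} showed that the surface gravity can be normalized to zero. As far as we know, it has remained open whether this case occurs.

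Our procedure resembles the study of complete affine $2$-tori by Baues and Goldman \cite{BG}. They normalize a distinguished vector field, attach a parallel $1$-form to it, and read the structure off the periods of that form. Polynomial tensors are controlled by compactness, which forces them to be invariant. We do the same on the closures of the generators, although our form is a different one and no theorem of \cite{BG} is invoked. The periods give a number $k$, which vanishes exactly in the degenerate case.

The main new step excludes $k=0$. In that case a generator can be pushed off the horizon to a timelike curve of infinite length, inside a region of finite volume. A Lorentzian version of the volume growth argument of Calabi and Yau \cite{Yau} forbids this.

\section{Generalities on horizons}

A {\em spacetime\/} $(M,g)$ is a smooth connected time-oriented Lorentz manifold of dimension $n+1\ge3$ and signature $(-,+,\dots,+)$. We use
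\[
R(X,Y)=[\nabla_X,\nabla_Y]-\nabla_{[X,Y]},\qquad
\Ric(X,Y)=\operatorname{tr}\big(W\mapsto R(W,X)Y\big).
\]
{\em Throughout we assume that $\Ric\ge0$ on null vectors.} This holds if $\Ric\ge0$ on timelike vectors, and also if $g$ is Einstein.

Let $\Sigma\subset M$ be a connected acausal topological hypersurface which is closed as a subset. We recall some facts from \cite[Chapter 14]{ON}. The domain of dependence $D(\Sigma)$ is open and globally hyperbolic, with Cauchy hypersurface $\Sigma$. A point lies in $\overline{D^+(\Sigma)}$ if and only if every past inextendible timelike curve from it meets $\Sigma$. The {\em future Cauchy horizon\/}
\[
H^+(\Sigma)=\overline{D^+(\Sigma)}\setminus D^+(\Sigma)
\]
is an achronal topological hypersurface, contained in $I^+(\Sigma)$ and disjoint from $I^-(D^+(\Sigma))$. By a {\em compact Cauchy horizon\/} we mean a nonempty compact $H^+(\Sigma)$. Past horizons are covered by reversing time.

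\begin{lemma}\label{lem:slab}
Let $H=H^+(\Sigma)$ be a compact Cauchy horizon. Then $H$ is homeomorphic to $\Sigma$, and $\overline{D^+(\Sigma)}$ is compact. Furthermore $D^+(\Sigma)\cup H\cup I^+(H)$ is a neighborhood of $H$.
\end{lemma}

\begin{proof}
Let $\theta_t$ be the flow of a complete future timelike vector field. The map $(x,t)\mapsto\theta_t(x)$ is injective on $\Sigma\times\R$. By invariance of domain it identifies $\Sigma\times\R$ with an open subset of $M$, and $\overline{D^+(\Sigma)}$ lies in the part where $t\ge0$. Since $H$ is achronal, the projection $H\to\Sigma$ is injective, hence open. It is onto because $H$ is compact and $\Sigma$ is connected. So $H$ is the graph of a continuous function $f>0$.

Points with $t>f(x)$ lie in $I^+(H)$, and hence outside $\overline{D^+(\Sigma)}$. Let $0<t<f(x)$. A past inextendible timelike curve from $(x,t)$ can be prolonged to start at $(x,f(x))$, so it meets $\Sigma$. Thus $(x,t)\in\overline{D^+(\Sigma)}\setminus H=D^+(\Sigma)$.
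\end{proof}

By a theorem of Larsson \cite{La} and Minguzzi \cite{Mi}, our curvature assumption implies that a compact Cauchy horizon is a smooth totally geodesic null hypersurface. We call any compact connected smooth totally geodesic null hypersurface $H$, without boundary, a {\em compact horizon.}

\subsection*{Connections}
A compact horizon inherits a torsionfree connection $\nabla$ and a parallel semidefinite metric $q=g|_{TH}$. A {\em generator field\/} is a smooth future null vector field $V$ tangent to $H$. It spans the kernel of $q$, so
\[
\nabla_XV=\omega(X)V\qquad(X\in TH)
\]
for a $1$-form $\omega$, the {\em connection form\/} of $V$. Replacing $V$ by $e^fV$ replaces $\omega$ by $\omega+df$. The function $\omega(V)$ is the {\em surface gravity.}

Since $\Lie_Vq=0$, the local spaces of generators are Riemannian manifolds of dimension $n-1$. That is, the generators form a {\em Riemannian flow.} By the Koszul formula $\nabla$ projects to the Levi-Civita connections of these spaces. Denote the pullback of their Ricci tensor by $\Ric^T$.

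We compute in frames $V,N,e_1,\dots,e_{n-1}$, where $N$ is null, $g(N,V)=1$, and the $e_i$ are orthonormal and orthogonal to $V$ and $N$. The next lemma is standard. Its first part underlies the ribbon argument of \cite{MI20}, and for the second compare \cite{ABL}. Products of $1$-forms are symmetric products.

\begin{lemma}\label{lem:identities}
We have $\iota_Vd\omega=0$. For every function $u$ on $H$,
\begin{equation}\label{eq:lie}
\Lie_{uV}\nabla=\Big(\nabla du+2\,\omega\,du+
u\big(\sym\nabla\omega+\omega^2+\tfrac12(\Ric-\Ric^T)\big)\Big)\otimes V .
\end{equation}
\end{lemma}

\begin{proof}
Let $X,Y\in TH$. Then $R(X,Y)V=d\omega(X,Y)V$ and $g(R(N,X)V,V)=0$. Taking the trace gives $\Ric(X,V)=d\omega(V,X)$. In particular $\Ric(V,V)=0$, so $V$ minimizes $\Ric$ on the null cone. The tangent space of the cone at $V$ is $TH$. Hence $\Ric(X,V)=0$, which is the first claim.

By the pair symmetry of $R$, the vector $R(V,X)Y$ is orthogonal to $TH$. Write it as $\rho(X,Y)V$. Then $g(R(N,X)Y,V)=\rho(Y,X)$, so that $\Ric=2\,\sym\rho+\Ric^T$ on $TH$. Now put $U=uV$ in
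\[
(\Lie_U\nabla)(X,Y)=\nabla^2_{X,Y}U+R(U,X)Y,
\]
and use that the left side is symmetric in $X$ and $Y$.
\end{proof}

\subsection*{Examples}
The flat metric $2\,dx\,dr+(1-\epsilon r)^2dy^2$ induces on the plane $r=0$ the affine structure with developing map $(x,y)\mapsto(x+\epsilon y^2/2,y)$. Dividing by a lattice of translations in $(x,y)$, we see that every complete affine torus of \cite{BG} is a degenerate compact horizon in a flat spacetime. So Theorem~\ref{thm:main} fails for horizons which are not Cauchy horizons.

The Nariai metric $2\,dv\,dr+r^2dv^2+g_{S^2}$ satisfies $\Ric=g$. Divide by $v\mapsto v+1$ composed with any rotation of $S^2$. Then $r=0$ is the Cauchy horizon of $r=1$, and it is degenerate. So the theorem also fails if the curvature is restricted only on null vectors.

\section{The tori of a compact horizon}\label{sec:tori}

\subsection*{Torus actions}
Call a generator field on a connected covering of $H$ {\em linear\/} if its flow $\phi_t$ is a dense one-parameter subgroup of a smoothly acting torus $\T$. By Lemma~\ref{lem:identities}, $\T$ preserves $d\omega$ as well as $q$. The word {\em invariant\/} refers to $\T$, and a bar denotes the average over $\T$. Call $H$ {\em taut\/} if $H$ itself carries a linear generator field.

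We use two theorems about Riemannian flows on closed manifolds.
\begin{itemize}
\item (Carri\`ere \cite{Ca}.) The closure of a leaf is an embedded torus, on which the foliation is smoothly conjugate to a linear foliation with dense leaves.
\item (Dom\'inguez \cite{Do}; for closedness see \cite{To}.) Some bundle-like metric has a basic and closed mean curvature form. In particular there are a generator field $V_1$ and a $1$-form $\alpha$ such that $\alpha(V_1)=1$ and $\chi=\iota_{V_1}d\alpha$ is closed.
\end{itemize}

\begin{lemma}\label{lem:torus}
Some connected regular covering $\hH$ of $H$ carries a linear generator field $V$ with the following properties.
\begin{itemize}
\item Every nontrivial deck transformation multiplies $V$ by a constant different from $1$.
\item $\T$ preserves the complete metric $q+\alpha^2$. If $\hH\ne H$, there are $\T$-orbits arbitrarily far apart.
\end{itemize}
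If some closed $1$-form is nowhere zero on the generators, then $H$ is taut.
\end{lemma}

\begin{proof}
Let $T$ be the closure of a generator. In linear coordinates on $T$, let $V_0=aV_1$ be a constant vector field, where $a>0$. The form $\chi|_T$ is closed and vanishes on $V_0$. It is therefore preserved by a flow of translations with dense orbits, and has constant coefficients. But the coefficients of $a\chi=\iota_{V_0}d\alpha$ have mean zero on $T$. Hence $\chi|_T=0$.

Let $\hH$ be the smallest covering on which $\chi$ is exact, say $\chi=dh$. The tori $T$ lift to $\hH$, and $h$ is constant on the lifts. Put $V=e^{-h}V_1$. Then
\[
\Lie_V\alpha=d(e^{-h})+e^{-h}\chi=0,
\]
so $V$ is a Killing field of $q+\alpha^2$ with relatively compact orbits. The isometry group acts properly, so the closure of the flow is a torus. A nontrivial deck transformation adds a nonzero constant to $h$. If there is one, then $h$ is an unbounded invariant function with bounded gradient. This gives both properties. For the last assertion take $\alpha$ closed, so that $\chi=0$.
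\end{proof}

\subsection*{The canonical parallel $1$-form}

\begin{lemma}\label{lem:canonical}
Let $V$ be a linear generator field. There is a unique function $u>0$ with $\bar u=1$ such that the connection form $\eta$ of
\[
\zeta=V/u
\]
is invariant. The function $k=\eta(V)$ is constant.
\end{lemma}

\begin{proof}
Since $d\omega$ is invariant, $\omega-\bar\omega$ is closed. A closed form has the same periods as its average, so $\omega-\bar\omega=df$. Take $u=e^f/\overline{e^f}$. Then $\eta=\bar\omega+d\log\overline{e^f}$ is invariant.

If $u'$ is another solution, then $d\log(u/u')$ is invariant. So $\T$ changes $\log(u/u')$ by constants. These define a homomorphism $\T\to\R$, and hence vanish. Thus $u/u'$ is invariant, and averaging gives $u=u'$. Finally $dk=\Lie_V\eta-\iota_Vd\omega=0$.
\end{proof}

Each $\T$-orbit $T$ is a flat torus, and $\eta$ restricts to a parallel $1$-form on it. Its {\em period class\/} in $H^1(T;\R)$ records the holonomy of the line bundle $\R V$. The number $k$ is the value of this class on the vector $V\in H_1(T;\R)$. Along an orbit $\phi_t(x)$ we have $\omega(V)=k+V\log u$, so an affine parameter $s$ is given by
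\begin{equation}\label{eq:affine}
\frac{ds}{dt}=e^{kt}\,u(\phi_tx).
\end{equation}
Thus the generators are all future incomplete if $k<0$, all past incomplete if $k>0$, and all complete if $k=0$. This alternative is known \cite{RB,GM,HM}.

For the field of Lemma~\ref{lem:torus}, deck transformations normalize $\T$ and preserve $\omega$. By uniqueness they preserve $\eta$. Since they rescale $V$,
\begin{equation}\label{eq:taut}
k\ne0\quad\Longrightarrow\quad\hH=H .
\end{equation}

\subsection*{Changes of time}

\begin{lemma}\label{lem:time}
Let $V$ be a linear generator field on $H$. If $\psi$ is a smooth function with $1+V\psi>0$, then $V/(1+V\psi)$ is linear. If $k\ne0$, there is a linear generator field $Z$ with $\nabla_ZZ=kZ$.
\end{lemma}

\begin{proof}
The map $\Phi(x)=\phi_{\psi(x)}(x)$ has differential $X\mapsto d\phi_{\psi(x)}(X+d\psi(X)V)$, which is invertible. Being a covering homotopic to the identity, $\Phi$ is a diffeomorphism. It carries $V/(1+V\psi)$ to $V$.

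Let $k\neq0$. As in \cite{HIW}, the positive function
\[
y(x)=|k|\int_{\{t\,:\,kt\le0\}}e^{kt}u(\phi_tx)\,dt
\]
solves $Vy+ky=ku$. It is smooth because the $\phi_t$ lie in a compact group. Write $y=e^{k\psi}$. Then $1+V\psi=u/y$, so $Z=y\zeta$ is linear. Its connection form $\eta+k\,d\psi$ takes the value $k$ on $Z$.
\end{proof}

\section{Periods as obstructions}

We need two lemmas. The first adapts the proof by Calabi and Yau \cite{Yau} that a complete open manifold of nonnegative Ricci curvature has infinite volume. For Lorentzian volume comparison see \cite{EJK,TG}, and for finite volume as a form of incompleteness see \cite{GH}. We write $d$ for the Lorentzian distance.

\begin{lemma}\label{lem:volume}
Let $D$ be a globally hyperbolic spacetime with $\Ric\ge0$ on timelike vectors, and let $S$ be a compact smooth spacelike Cauchy hypersurface. If $I^+(S)$ has finite volume, then $d(S,\cdot)$ is bounded.
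\end{lemma}

\begin{proof}
Let $\nu$ be the future unit normal of $S$. Choose $a>0$ such that $\exp(a\nu_x)$ is defined for all $x\in S$, and put
\[
O_x=I^+(S)\cap I^-(\exp(a\nu_x)).
\]
For $x'$ near $x$, the set $O_{x'}$ contains the nonempty open set $I^+(S)\cap I^-(\exp(\frac a2\nu_x))$. By compactness there is $v_0>0$ with $\vol(O_x)\ge v_0$ for all $x$.

Let $p$ be a point with $L=d(S,p)>a$, and put $b=L-a$. The distance $L$ is realized by a geodesic normal to $S$, starting at some $x$. The reverse triangle inequality gives
\begin{equation}\label{eq:shell}
b<d(y,p)\le L\qquad(y\in O_x).
\end{equation}

For a past unit timelike vector $w$ at $p$, let $\tau(w)$ be the supremum of those $t$ for which $\exp_p(tw)$ is defined, lies in $I^+(S)$, and satisfies $d(\exp_p(tw),p)=t$. These $t$ form an interval. The function $\tau$ is measurable, since $d$ is continuous, and $\tau\le L$.

A timelike geodesic does not maximize beyond a conjugate point, nor beyond a point reached by a second maximizing geodesic \cite[Chapter 9]{BEE}. Hence $(t,w)\mapsto\exp_p(tw)$ is injective on $\{0<t<\tau(w)\}$, with Jacobian $J(t,w)>0$. By the Raychaudhuri equation $J^{1/n}$ is concave in $t$, and it vanishes at $t=0$. So $J(t,w)/t^n$ is nonincreasing. When $\tau(w)>b$ this gives
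\[
\int_0^bJ\,dt\ \ge\ \frac{J(b,w)}{b^n}\,\frac{b^{n+1}}{n+1},\qquad
\int_b^{\tau(w)}J\,dt\ \le\ \frac{J(b,w)}{b^n}\,\frac{L^{n+1}-b^{n+1}}{n+1}.
\]
Integrate over all such $w$. The first integral yields at most $\vol(I^+(S))$. The second yields at least $\vol(O_x)$, because each $y\in O_x$ is joined to $p$ by a maximizing geodesic, whose length satisfies \eqref{eq:shell}. Therefore
\[
v_0\ \le\ \bigg(\Big(\frac{L}{L-a}\Big)^{n+1}-1\bigg)\,\vol(I^+(S)).
\]
The right side tends to zero as $L\to\infty$, so $L$ is bounded.
\end{proof}

The second lemma deforms a generator. Hawking and Ellis \cite[Lemma 8.5.5]{HE} use a first-order deformation to exclude past incomplete generators, that is, $k>0$. When $k=0$ the quadratic terms matter, and the distance to the horizon must decay like $1/t$.

\begin{lemma}\label{lem:curve}
Let $H=H^+(\Sigma)$ be a compact Cauchy horizon, and let $V$ be as in Lemma~\ref{lem:torus}. If $k\ge0$, then $D^+(\Sigma)$ contains a future timelike curve of infinite length which leaves every compact subset of $D(\Sigma)$.
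\end{lemma}

\begin{proof}
Fix a $\T$-orbit $T$ and identify it with its image in $H$. Choose a smooth null vector field $N$ along $T$ with $g(N,\zeta)=1$. It is past directed and transverse to $H$. Define
\[
F(x,r)=\exp_x(rN_x)\qquad(x\in T,\ 0\le r\le r_0).
\]
If $r_0$ is small and $r>0$, then $F(x,r)$ is near $H$ and not on $H$. It is not in $I^+(H)$, since it lies in the causal past of $x$ and $H$ is achronal. By Lemma~\ref{lem:slab} it lies in $D^+(\Sigma)$.

Let $G=F^*g$. The $r$-curves are null geodesics, so $G(\partial_r,\partial_r)=0$ and $G(V,\partial_r)$ is independent of $r$. Thus $G(V,\partial_r)=u$. At $r=0$ we have $G(V,V)=0$ and
\[
\partial_rG(V,V)=2g(\nabla_VN,V)=-2u\,g(N,\nabla_V\zeta)=-2ku\le0 .
\]
Since $T$ is compact, $G(V,V)\le Kr^2$ and $u\ge u_0$ for positive constants $K$ and $u_0$. Choose $0<\delta\le\min(r_0,u_0/K)$ and $x\in T$, and put
\[
c(t)=F(\phi_tx,\,\delta/t)\qquad(t\ge1).
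\]
Then
\[
g(\dot c,\dot c)=G(V,V)-\frac{2u\delta}{t^2}\ \le\ \frac{K\delta^2-2u_0\delta}{t^2}\ \le\ -\frac{u_0\delta}{t^2}.
\]
So $c$ is timelike, of length at least $\sqrt{u_0\delta}\int_1^\infty dt/t=\infty$. It is future directed, because its product with the past null vector $F_*\partial_r$ is $u>0$. It approaches $H$, which is disjoint from $D(\Sigma)$.
\end{proof}

\begin{thm}\label{thm:main}
Let $H=H^+(\Sigma)$ be a compact Cauchy horizon in a spacetime with $\Ric\ge0$ on timelike vectors. Then every generator of $H$ is future incomplete. Moreover $H$ is taut and carries a generator field $Z$ with $\nabla_ZZ=-Z$.
\end{thm}

\begin{proof}
We work in the spacetime $D=D(\Sigma)$. By Bernal and S\'anchez \cite{BS} it has a smooth spacelike Cauchy hypersurface $S$. This is homeomorphic to $\Sigma$, hence compact by Lemma~\ref{lem:slab}.

\medskip\noindent\emph{The distance from $S$ is bounded:}
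The future of $S$ in $D$ is contained in the union of $D^+(\Sigma)$ and the compact set $J^+(S)\cap J^-(\Sigma)$. By Lemma~\ref{lem:slab} it has compact closure in $M$, and so finite volume. Lemma~\ref{lem:volume} applies.

\medskip\noindent\emph{The period $k$ is negative:}
Otherwise Lemma~\ref{lem:curve} gives a timelike curve $c$ of infinite length which is future inextendible in $D$. It eventually lies in $I^+(S)$. Hence $d(S,c(t))\to\infty$, a contradiction.

\medskip
By \eqref{eq:affine} all generators are future incomplete, and by \eqref{eq:taut} $H$ is taut. Divide the field of Lemma~\ref{lem:time} by $|k|$ to obtain $Z$.
\end{proof}

The hypothesis covers vacuum with cosmological constant $\Lambda\le0$, and all matter obeying the strong energy condition.

\subsection*{Vacuum spacetimes}
Suppose that $\Ric=0$, and that a compact Cauchy horizon $H=H^+(\Sigma)$ has a generator field of constant nonzero surface gravity. Petersen and R\'acz \cite{PR} proved that this field extends to a smooth Killing field on $D(\Sigma)\cup H$. Petersen \cite{Pe} extended it to an open neighborhood of that set. By Theorem~\ref{thm:main}, such a generator field always exists.

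\begin{corollary}\label{cor:vacuum}
Let $H=H^+(\Sigma)$ be a compact Cauchy horizon in a smooth Ricci-flat spacetime. Then a neighborhood of $D(\Sigma)\cup H$ carries a Killing field which restricts to a generator field on $H$.
\end{corollary}

In particular, a globally hyperbolic vacuum spacetime without Killing fields has no compact Cauchy horizon in any smooth vacuum extension.

\section{Horizons in Einstein spacetimes}

Now let $\Ric=\lambda g$ for a constant $\lambda$, and let $H$ be any compact horizon.

\subsection*{Invariant tensors}
The following lemma resembles the principle, used in \cite{BG}, that polynomial tensors on a complete affine torus are invariant.

\begin{lemma}\label{lem:poly}
Let $V$ be a linear generator field on $H$, and let $A$ be a smooth section of a $\T$-equivariant vector bundle. Let $P$ be an invariant endomorphism of this bundle with real eigenvalues. If $\Lie_VA+PA$ is invariant, then so is $A$.
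\end{lemma}

\begin{proof}
For fixed $x$, the curve $a(t)=(\phi_t^*A)_x$ satisfies $a''+P_xa'=0$. Its components are therefore linear combinations of functions $t^je^{ct}$ with $c$ real. They are bounded on $\R$ since $\T$ is compact, so they are constant.
\end{proof}

\subsection*{The averaged connection}
Let $V$ be a linear generator field on a covering of $H$, with $u,\zeta,\eta,k$ as in Lemma~\ref{lem:canonical}. The average $\bar\nabla$ of $\nabla$ is torsionfree and preserves $q$. By the Koszul formula,
\[
\nabla=\bar\nabla+C\otimes V
\]
for a symmetric $2$-tensor $C$. Thus $\Lie_V\nabla=u\,\Lie_VC\otimes\zeta$, and $\nabla\beta=\bar\nabla\beta-\beta(V)C$ for every $1$-form $\beta$. Applying \eqref{eq:lie} to $V=u\zeta$ gives
\begin{equation}\label{eq:basic}
\Lie_V(uC)+k\,uC=\bar\nabla du+2\,\eta\,du+uB,
\end{equation}
where
\[
B=\sym\bar\nabla\eta+\eta^2+\tfrac12(\lambda q-\Ric^T)
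\]
is invariant. Suppose that $k=0$. Since $\bar u=1$, averaging \eqref{eq:basic} gives $B=0$. In this case $\eta$ descends to the local spaces of generators, and we obtain the usual equation of an extremal horizon:
\begin{equation}\label{eq:extremal}
\Ric^T=\lambda q+2\,\sym\nabla\eta+2\eta^2 .
\end{equation}

The next proof is Myers' argument, in the transverse form of \cite{He}. Its use with \eqref{eq:extremal} follows \cite{KW}.

\begin{lemma}\label{lem:myers}
If $\lambda>0$, then $H$ is taut.
\end{lemma}

\begin{proof}
Take $\hH$ and $V$ from Lemma~\ref{lem:torus}. By \eqref{eq:taut} we may assume that $k=0$. Let $c:[0,\ell]\to\hH$ be a shortest unit speed geodesic of $q+\alpha^2$ between two distinct $\T$-orbits. It is orthogonal to the Killing field $V$, so it projects to a geodesic in the successive local spaces of generators. A variation of the projection with fixed ends lifts to horizontal curves of the same lengths, joining the same two orbits. Second variation therefore gives
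\[
(n-2)\int_0^\ell (f')^2\ \ge\ \int_0^\ell f^2\,\Ric^T(\dot c,\dot c),
\qquad f(t)=\sin(\pi t/\ell).
\]
Put $y=\eta(\dot c)$. By \eqref{eq:extremal}, $\Ric^T(\dot c,\dot c)=\lambda+2y'+2y^2$. Also
\[
\int f^2(2y'+2y^2)=\int\big(2f^2y^2-4ff'y\big)\ \ge\ -2\int(f')^2 .
\]
Hence $\ell^2\le n\pi^2/\lambda$. By Lemma~\ref{lem:torus}, $\hH=H$.
\end{proof}

When $k=0$, making $\zeta$ linear amounts to solving $V\psi=u-1$. For general $u$ this is a problem of small divisors. Here \eqref{eq:basic} turns it into an elliptic problem.

\begin{lemma}\label{lem:linear}
If $H$ is taut, it carries a linear generator field $Z$ of constant surface gravity with $\Lie_Z\nabla=0$.
\end{lemma}

\begin{proof}
Let $V$ be a linear generator field on $H$. If $k\ne0$, take $Z$ from Lemma~\ref{lem:time}.

Suppose that $k=0$. Take traces with respect to an invariant Riemannian metric, and put
\[
\Delta f=\operatorname{tr}(\bar\nabla df+2\,\eta\,df),\qquad w=\operatorname{tr}(uC).
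\]
Since $B=0$, \eqref{eq:basic} gives $\Delta u=Vw$. The operator $\Delta$ is elliptic of index zero and commutes with $\T$. By the maximum principle its kernel consists of the constants. Its cokernel is therefore a real line, on which $\T$ must act trivially. So every function with zero $\T$-average lies in its image.

Choose a smooth $\psi$ with $\Delta\psi=w-\bar w$. Then $\Delta(V\psi-u)=0$, so $V\psi-u$ is constant. Averaging shows that $u=1+V\psi$. By Lemma~\ref{lem:time}, $Z=\zeta$ is linear, and its surface gravity is zero.

In both cases the connection form $\omega_Z$ of $Z$ satisfies $\Lie_Z\omega_Z=dk+\iota_Zd\omega_Z=0$. Now apply Lemma~\ref{lem:canonical} and \eqref{eq:basic} to $Z$ and its own torus. The new function $u$ is $1$, so the new tensor $C$ has $\Lie_ZC+kC$ invariant. By Lemma~\ref{lem:poly}, $C$ is invariant, and hence so is $\nabla$.
\end{proof}

\begin{thm}\label{thm:analytic}
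Let $H$ be a compact horizon in an analytic spacetime with $\Ric=\lambda g$. Suppose that $H$ is a Cauchy horizon, or that $\lambda>0$, or that $H$ is taut. Then a neighborhood of $H$ carries a Killing field which restricts to a generator field on $H$.
\end{thm}

\begin{proof}
If $\lambda\le0$, then $\Ric\ge0$ on timelike vectors. So $H$ is taut in all three cases, by Theorem~\ref{thm:main} and Lemma~\ref{lem:myers}. Let $Z$ be as in Lemma~\ref{lem:linear}, with flow $\phi_t$, torus $\T$, connection form $\omega$ and surface gravity $k$. We carry out the induction of \cite{MI83} on the curvature, instead of on the metric coefficients.

\medskip\noindent\emph{The action extends to $E=TM|_H$:}
Choose an invariant $1$-form $\beta$ with $\beta(Z)=1$. Let $N$ be the null section of $E$ with $g(N,\cdot)|_{TH}=\beta$. Declaring $N$ invariant extends the action on $TH$ to an isometric action on $E$. This action preserves the connection of $E$, because a skew endomorphism which vanishes on a hyperplane is zero. Thus covariant derivatives along $H$ of invariant tensors are invariant.

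On $E$ we have $\nabla_Z=\Lie_Z+P$, where $P$ is an invariant skew endomorphism with $PX=\omega(X)Z$ for $X\in TH$. On the quotients of the flag $\R Z\subset TH\subset E$ it acts by $k$, $0$ and $-k$. So it has real eigenvalues on every tensor bundle of $E$. By Lemma~\ref{lem:poly}, for any tensor $A$ and real constant $c$,
\begin{equation}\label{eq:principle}
\nabla_ZA+cA\ \text{ invariant}\quad\Longrightarrow\quad A\ \text{ invariant}.
\end{equation}

\medskip\noindent\emph{$R$ is invariant:}
Regard $R$ as a $2$-form with values in $\operatorname{End}(E)$, and let $X,Y$ range over $TH$. The part $R(X,Y)$ is the curvature of $E$, hence invariant. The identities
\begin{align*}
g(R(Z,N)X,Y)&=g(R(X,Y)Z,N),\\
g(R(Z,N)Y,N)&=\lambda g(N,Y)-\textstyle\sum_ig(R(Y,e_i)e_i,N)
\end{align*}
show that $R(Z,\cdot)$ is invariant too. Since $TH$ and $\R Z$ are parallel along $H$, the tensors $(\nabla_XR)|_{TH\times TH}$ and $(\nabla_XR)(Z,\cdot)$ are invariant. The second Bianchi identity and its contraction read
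\begin{align*}
(\nabla_ZR)(N,X)+(\nabla_NR)(X,Z)+(\nabla_XR)(Z,N)&=0,\\
(\nabla_ZR)(N,X)+(\nabla_NR)(Z,X)+\textstyle\sum_i(\nabla_{e_i}R)(e_i,X)&=0 .
\end{align*}
Their sum shows that $(\nabla_ZR)(N,X)$ is invariant. Thus $\nabla_ZR$ is invariant, and by \eqref{eq:principle} so is $R$.

\medskip\noindent\emph{Every $\nabla^mR$ is invariant:}
Suppose that $\nabla^jR$ is invariant along $H$ for all $j\le m$, and put $Q=\nabla^mR$. It suffices to prove that $A=\nabla_NQ$ is invariant. In an Einstein manifold, $\Box Q$ is a universal linear combination of contractions of the tensors $\nabla^iR\otimes\nabla^{m-i}R$. So it is invariant along $H$. On the other hand,
\[
\Box Q=2\nabla_ZA-2\nabla_{\nabla_ZN}Q+R(N,Z)\cdot Q+\textstyle\sum_i\nabla^2_{e_i,e_i}Q .
\]
The last two terms are invariant, because $H$ is totally geodesic. The vector field $\nabla_ZN+kN$ is invariant and tangent to $H$. Hence $\nabla_ZA+kA$ is invariant, and \eqref{eq:principle} applies.

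\medskip\noindent\emph{The flow extends to isometries:}
Identify a neighborhood of $H$ with $H\times(-\epsilon,\epsilon)$ by $(x,r)\mapsto\exp_x(rN_x)$. Fix $t$ and $x$. The linear isometry $E_x\to E_{\phi_tx}$ preserves all $\nabla^mR$. Since $g$ is analytic, it is the differential of a local isometry $\Psi$ \cite[Chapter VI, Theorem 7.2]{KN}.

As $H$ is totally geodesic, $\Psi$ restricts to a local affine map of $H$. This map has the same $1$-jet at $x$ as $\phi_t$, so the two agree near $x$. It follows that $\Psi$ preserves $N$, and equals $\phi_t\times\mathrm{id}$ near $x$. Thus $(\phi_t\times\mathrm{id})^*g-g$ vanishes near $r=0$. It is analytic in $r$, so it vanishes identically. The generator of the flow $\phi_t\times\mathrm{id}$ is the required Killing field.
\end{proof}

For $\lambda>0$ we do not know whether analyticity can be dropped in the degenerate case.

\subsection*{Stationary horizons}
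The event horizon of a stationary black hole becomes compact after dividing by a time translation. This gives the following result, with no condition on the surface gravity or on the rotation of the generators.

\begin{corollary}
Let $\mathcal H$ be an embedded totally geodesic null hypersurface in an analytic Einstein spacetime, and let $\sigma_t$ be a one-parameter group of isometries. Suppose that $(t,x)\mapsto\sigma_t(x)$ is a diffeomorphism $\R\times S\to\mathcal H$, where $S$ is a closed connected spacelike submanifold. Then a neighborhood of $\mathcal H$ carries a Killing field which restricts to a generator field on $\mathcal H$.
\end{corollary}

\begin{proof}
Exponentiating a $\sigma_t$-invariant transverse vector field gives an equivariant local diffeomorphism $\mathcal H\times(-\epsilon,\epsilon)\to M$. Pull back the metric and the analytic structure, and divide by $\sigma_1$. The image of $\mathcal H$ is a compact horizon. The closed form $dt$ is nowhere zero on its generators, so it is taut by Lemma~\ref{lem:torus}. Lift the Killing field of Theorem~\ref{thm:analytic}, and restrict it to a neighborhood of $\mathcal H$ which embeds in $M$.
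\end{proof}

\end{document}
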